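# Levenshtein's bound is asymptotically sharp for every alphabet and index: a rounding theorem for difference and sum bases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the minimum redundancy of a $q$-ary difference system of sets of index $\rho$ in $\mathbb Z_v$ is $(1+o(1))\sqrt{q\rho v/(q-1)}$, uniformly in $q$ and $\rho$. This answers the main asymptotic question of Fujiwara and Tonchev. The proof rests on a theorem that turns a continuous covering by sums or differences into a discrete covering of any prescribed multiplicity, including one, with no asymptotic loss. It follows that every cyclic group $\mathbb Z_v$ has a difference basis of size $(1+o(1))\sqrt v$ and a sum basis of size $(1+o(1))\sqrt{2v}$. It also follows that the classical constants for difference bases, sparse rulers and additive 2-bases of intervals equal their continuous relaxations. In particular, Wichmann's rulers are not asymptotically optimal.

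## 1. Results

### 1.1 Difference systems of sets

A *difference system of sets* (DSS) of index $\rho$ is a family of disjoint sets $A_1,\dots,A_q\subseteq\mathbb Z_v$ such that every nonzero residue has at least $\rho$ representations $x-y$ with $x,y$ in different sets. Its *redundancy* is $\sum|A_i|$, and $r_q(v,\rho)$ is the least possible redundancy. We allow empty sets. Since splitting a set preserves the DSS property, this matters only when $q$ exceeds the redundancy.

Levenshtein [19] introduced these systems to build self-synchronizing codes from cosets of linear codes. He proved
$$r_q(v,\rho)\ge\sqrt{q\rho(v-1)/(q-1)},$$
and showed that this is asymptotically sharp when $q=2$ and $\rho=o(v)$. Fujiwara and Tonchev [8] singled out the asymptotic behaviour of $r_q(v,\rho)$, especially for small $q$ and $\rho$, as the most important open problem of the subject. Tsunoda and Fujiwara [26] proved sharpness for fixed $q$ when $\rho$ is proportional to $v$, by a random construction. Such a construction fails for bounded $\rho$, because it misses a positive proportion of the differences. To my knowledge, the case $q\ge3$ with fixed $\rho$ has remained open.

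**Theorem 1.** *For every $\varepsilon>0$ there is $v_0$ with the following property. Let $v\ge v_0$, $q\ge2$, $\rho\ge1$ and $\Lambda=\sqrt{q\rho v/(q-1)}$. If $(1+\varepsilon)\Lambda\le v$, there is a DSS with these parameters and redundancy at most $(1+\varepsilon)\Lambda$. Consequently*
$$r_q(v,\rho)=(1+o(1))\sqrt{\frac{q\rho v}{q-1}}\qquad(v\to\infty),$$
*uniformly over all $q,\rho$ for which a DSS exists.*

### 1.2 Bases of cyclic groups

**Theorem 2.** *As $v\to\infty$ through all integers:*

1. *the smallest $A\subseteq\mathbb Z_v$ with $A-A=\mathbb Z_v$ has size $(1+o(1))\sqrt v$;*
2. *the smallest $A\subseteq\mathbb Z_v$ with $A+A=\mathbb Z_v$ has size $(1+o(1))\sqrt{2v}$.*

Part 1 was known for special orders, such as those of Singer's difference sets [25]. Banakh and Gavrylkiv [2] state the general case as an open problem and obtain the constant $1.1526\ldots$.

For part 2, the best constants I know of were $\sqrt3$ for all large $v$ [13] and $\sqrt{8/3}$ for infinitely many $v$ [4]. Problem 33 of Green's list [12] asks whether $\sqrt2$ is attainable for infinitely many $v$.

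### 1.3 Bases of intervals

Define three minimum sizes.

- $\Delta_\rho(n)$ is the least size of $A\subseteq\mathbb Z$ such that each of $1,\dots,n$ has at least $\rho$ representations as a difference. For $\rho=1$ these are *difference bases*.
- $\Delta^*(n)$ is the least size of $A\subseteq\{0,\dots,n\}$ with $A-A\supseteq\{0,\dots,n\}$. These are *sparse rulers*.
- $\Sigma(n)$ is the least size of $A\subseteq\{0,\dots,n\}$ with $A+A\supseteq\{0,\dots,n\}$. This is Rohrbach's problem [22].

Let $\lambda$ be Lebesgue measure on $[0,1]$. For a finite positive measure $\mu$ on $\mathbb R$, let $\|\mu\|$ be its mass and $\tilde\mu$ its reflection. Put
$$\begin{aligned}
c_1&=\inf\{\|\mu\|^2:\ \mu*\tilde\mu\ge\lambda\},\\
c_2&=\inf\{\|\mu\|^2:\ \mu*\tilde\mu\ge\lambda,\ \operatorname{supp}\mu\subseteq[0,1]\},\\
c_3&=\inf\{\|\mu\|^2:\ \mu*\mu\ge2\lambda,\ \operatorname{supp}\mu\subseteq[0,1]\}.
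\end{aligned}$$

**Theorem 3.** *For every fixed $\rho\ge1$, as $n\to\infty$,*
$$\frac{\Delta_\rho(n)^2}{\rho n}\to c_1,\qquad\frac{\Delta^*(n)^2}{n}\to c_2,\qquad\frac{\Sigma(n)^2}{n}\to c_3 .$$
*Moreover $c_1\le c_2<2.4368$ and $c_3\le8/\pi$.*

The table compares this with the best earlier asymptotic bounds known to me.

| Quantity | Lower bound | Previous upper bound | New upper bound |
|---|---|---|---|
| $\Delta_1(n)^2/n$ | $2.4344$ [17], not sharp [3] | $2.6572$ [11], then $2.639$ [10] | $2.4368$ |
| $\Delta^*(n)^2/n$ | $2.4344$ [17] | $3$ [27] | $2.4368$ |
| $\Sigma(n)^2/n$ | $2.181$ [28] | $294/85=3.458\ldots$ [14] | $8/\pi=2.546\ldots$ |

The second row refutes the conjecture that Wichmann's rulers [27] are optimal for large numbers of marks.

The first two limits were known to exist [21, 24, 9]. Kravitz [15], following Cilleruelo, Ruzsa and Vinuesa [7], identified the first with a continuous constant in the further limit $\rho\to\infty$. Theorem 3 shows that it does not depend on $\rho$.

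The number $2.4368$ uses a computer-assisted result of Chen and Gu [6, §5.2]: there is a positive measure on $[0,1]$ with $\mu*\tilde\mu\ge\lambda$ and $\|\mu\|^2<2.436778$. They note that their work gives no bound for sparse rulers or for $\rho=1$. Nothing else here depends on a computation, and Section 7.3 proves $c_2\le49/19<2.579$ by hand.

## 2. The rounding theorem

Fix a sign $\sigma\in\{1,-1\}$ and write $x\circ y=x+\sigma y$. For a measure or density $f$, let $f\circ f$ be the image of $f\times f$ under $\circ$. Write $\mathbb T=\mathbb R/\mathbb Z$ and $[k]=\{1,\dots,k\}$. For $J\subseteq\mathbb T$, put $J_v=\{z\in\mathbb Z_v:z/v\in J\}$. In discrete contexts, intervals consist of integers.

Through Section 6 we fix the following data:

- a continuous probability density $f$ on $\mathbb T$, a closed arc $J$ (possibly all of $\mathbb T$), and $\gamma>0$ with $f\circ f\ge\gamma$ on $J$;
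- an integer $k\ge2$ and a nonempty set $E$ of ordered pairs of distinct elements of $[k]$.

We assume:

**(O)** If $\sigma=1$, then $E$ never contains both $(a,b)$ and $(b,a)$. If $\sigma=-1$, then $J\cap(-J)=\emptyset$.

**Theorem 4.** *For every integer $\rho\ge1$ and every $\varepsilon>0$ there are $v_0$ and $K$ such that, for all integers $v\ge v_0$ and $1\le m\le v^{1/4}$, there are disjoint sets $A_1,\dots,A_k\subseteq\mathbb Z_v$ with these properties.*

(a) *$|A_a|\le(1+\varepsilon)\,m\sqrt{\rho v/(\gamma|E|)}$ for each $a$.*

(b) *For each $x\in\bigcup A_a$, the point $x/v$ is within $\varepsilon$ of $\operatorname{supp}f$.*

(c) *Every $z\in J_v\setminus Z$ has at least $\rho m^2$ representations $z=x\circ y$ with $(x,y)\in\bigcup_{(a,b)\in E}A_a\times A_b$. Here $Z$ is a union of at most $K$ intervals and $|Z|\le\varepsilon v$.*

**Outline.** A random set with density $f$ is efficient when each $z$ is to be represented a large number $p$ of times. We start from such a set and replace each element by a subset of an auxiliary group. We arrange that the $p$ representations of a given $z$ cover disjoint parts of that group, each of density $1/p$. This removes the multiplicity at no cost.

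Linear algebra provides these subsets if the representations of $z$, viewed as edges of a graph, form an induced matching. Sections 3 and 4 arrange this. Sections 5 and 6 construct the subsets and encode the auxiliary group in the digits of an integer.

**Sources of ideas.** Digit products with Singer sets go back to Rédei and Rényi [21]. Lemma 5 is suggested by self-affine tilings [16]. The Cartesian powers in Lemma 6 are a standard way to get many differences and few sums; see Ruzsa [23]. Alon, Moitra and Sudakov [1] showed that nearly complete graphs can be decomposed into large induced matchings, and Proposition 7 is an arithmetic version of that phenomenon. Lemma 8 is in the spirit of McFarland's difference sets [20]. Lemma 9 uses Lenstra's exceptional sequences [18].

## 3. Two auxiliary constructions

The first lemma gives an efficient difference basis in which consecutive residues usually have representations with the same "colours".

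**Lemma 5.** *For every $\xi>0$ there exist an integer $N_0$, a set $Y\subseteq[0,N_0)$ with $|Y|^2\le(1+\xi)N_0$, a function $\kappa$ on $Y$, and $N_0$-periodic maps $y,y':\mathbb Z\to Y$ such that $y(z)-y'(z)\equiv z\pmod{N_0}$ for all $z$, and all but at most $\xi N_0$ residues $z$ satisfy*
$$\kappa(y(z+1))=\kappa(y(z))\ne\kappa(y'(z))=\kappa(y'(z+1)).\tag{1}$$

*Proof.* Let $s$ be prime and $g=s^2+s+1$. By Singer's theorem [25], there is $S\subseteq\mathbb Z_g$ with $|S|=s+1$ and $S-S=\mathbb Z_g$. For each residue $z$, choose $\alpha(z),\alpha'(z)\in S$ with difference $z$. Represent the elements of $S$ in $[0,g)$, and define the integer $d(z)=\alpha(z)-\alpha'(z)$. Then $d$ is $g$-periodic, $d(z)\equiv z\pmod g$ and $|d(z)|<g$.

Let $\theta$ be the proportion of residues with $d(z+1)\ne d(z)+1$. Translate $S$ and the chosen pairs by a uniformly random residue. Then $\alpha'(z)$ is uniform on $[0,g)$, so $\Pr(d(z)\ne z)=|z|/g$ for $|z|<g$. Hence
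$$\mathbb E\theta\le\frac1{g^2}\sum_{|z|<g/2}(|z|+|z+1|)=\frac{g^2+1}{2g^2}\le\frac23 .$$
Fix a translate with $\theta\le2/3$.

Define $F(z)=(z-d(z))/g$, so that $F(z+gj)=F(z)+j$. Let $F^n$ denote the $n$-th iterate. We claim that
$$D_n=\{z:F^n(z)\ne F^n(z+1)\}$$
is $g^n$-periodic and has density $\theta^n$. This is clear for $n=0$. Write $z=z_0+gj$ with $0\le z_0<g$. If $d(z_0+1)=d(z_0)+1$, then $F(z)=F(z+1)$. Otherwise $0<|F(z+1)-F(z)|<2$, so
$$\{F(z),F(z+1)\}=\{j+c,\ j+c+1\}$$
with $c$ depending only on $z_0$. In that case $z\in D_{n+1}$ if and only if $j+c\in D_n$. The claim follows by induction. The identity $F(z_0+gj)=F(z_0)+j$ also shows, by induction, that $\{z:g\mid F^n(z)\}$ has density $1/g$.

Put $N_0=g^{n+1}$. Let $Y$ consist of the numbers in $[0,N_0)$ all of whose $n+1$ base-$g$ digits lie in $S$, and let $\kappa$ be the digit of $g^n$. Set
$$y(z)=\sum_{i=0}^n\alpha(F^i(z))g^i,\qquad y'(z)=\sum_{i=0}^n\alpha'(F^i(z))g^i .$$
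These maps are $N_0$-periodic, and telescoping gives $y(z)-y'(z)=z-N_0F^{n+1}(z)$.

Condition (1) holds unless $z\in D_n$ or $g\mid F^n(z)$. So it fails with density at most $(2/3)^n+1/g$. Also $|Y|^2/N_0=((s+1)^2/g)^{n+1}$. Choose $n$ large and then $s$ large. ∎

**Lemma 6.** *For every $\delta>0$ there are finite sets $B_1,\dots,B_k\subseteq\mathbb Z$ of a common size $\beta\ge1$ such that*
$$|B_a+\sigma B_b|\ge(1-\delta)\beta^2\quad(a\ne b),\qquad|B_a-\sigma B_b|\le\delta\beta^2\quad(\text{all }a,b).$$

*Proof.* Let $n\ge3$ and $S=\{2,4,\dots,2^n\}$. Then $|S-S|=n^2-n+1$ and $|S+S|=n(n+1)/2$.

If $\sigma=-1$, put $B'_a=S$ for every $a$.

If $\sigma=1$, work in a lattice with one coordinate for each set $\{a,c\}\subseteq[k]$, allowing $a=c$. Let $B'_a$ be the product set whose $\{a,c\}$-coordinate ranges over $S$ if $a<c$, over $-S$ if $a>c$, and over $[n]$ if $a=c$. Its other coordinates are zero. Then $|B'_a|=n^k$, and for $a\ne b$,
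$$|B'_a+B'_b|=n^{2k-2}|S-S|,\quad|B'_a-B'_b|=n^{2k-2}|S+S|,\quad|B'_a-B'_a|\le n^{2k-2}(2n-1).$$

For either sign, the required inequalities hold for the $B'_a$ with $1-1/n$ in place of $1-\delta$ and $2/3$ in place of $\delta$. Taking $j$-th Cartesian powers replaces these constants by $(1-1/n)^j$ and $(2/3)^j$. Choose $j$ large and then $n$ large. Finally, apply a homomorphism to $\mathbb Z$ that is injective on each of the finitely many finite sets involved. ∎

## 4. Representations that form induced matchings

When $H\mid M$, a *block* of $\mathbb Z_M$ is one of the intervals $[jH,(j+1)H)$.

**Proposition 7.** *Let $0<\eta<1$ and let $H\ge1$ be an integer. For every sufficiently large integer $h$, there are arbitrarily large multiples $M$ of $H$ for which the following objects exist:*

- *disjoint sets $U_1,\dots,U_k\subseteq\mathbb Z_M$, whose elements are called vertices;*
- *a family $\mathcal R$ of blocks contained in $J_M$;*
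- *a set of edges $(u,w)\in U_a\times U_b$, each having type $(a,b)\in E$ and value $u\circ w\in\bigcup\mathcal R$.*

*They have these properties.*

(i) *$|U_a|^2\le(1+\eta)hM/\gamma$. Distinct vertices have cyclic distance at least $H$. For each vertex $u$, the point $u/M$ is within $\eta$ of $\operatorname{supp}f$.*

(ii) *$|J_M\setminus\bigcup\mathcal R|\le\eta M$. Each $z\in\bigcup\mathcal R$ is the value of at least $h$ edges of each type in $E$.*

(iii) *If $e\ne e'$ are edges with values in the same block, $u$ is an endpoint of $e$, and $w$ is an endpoint of $e'$, then $(u,w)$ is not an edge.*

*Proof.* **Parameters.** Put $\xi=\eta/(12k^2H)$ and let $h\ge\xi^{-3}$.

If $\sigma=-1$, apply Lemma 5 and call $z$ *regular* if it satisfies (1). If $\sigma=1$, take $N_0=1$, $Y=\{0\}$ and $y=y'=0$, and call every $z$ regular. In both cases $y(z)\circ y'(z)\equiv z\pmod{N_0}$.

Put $\nu=N_0\|f\|_\infty$, and choose $0<\delta\le\xi$ with
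$$2H\nu k^4(2h/\gamma)^2\delta\le\xi.\tag{2}$$
Take the sets $B_a$ from Lemma 6 and multiply all their elements by $N_0H$. For $(a,b)\in E$, choose $\Pi_{ab}\subseteq B_a\times B_b$ of size at least $(1-\delta)\beta^2$ on which $\circ$ is injective.

Now let $M\to\infty$ through multiples of $N_0H$. Asymptotic notation in this proof refers to this limit. For large $M$, the map $\circ$ is injective on $\Pi_{ab}$ modulo $M$. Put
$$n=\left\lceil\beta^{-1}\sqrt{(1+5\xi)hM/\gamma}\right\rceil .$$
For large $M$ we have $(n\beta)^2\le(1+\eta)hM/\gamma\le2hM/\gamma$.

Call a block *admissible* if it lies in $J_M$ and all its elements are regular. Admissible blocks cover all but at most $H\xi M+2H$ elements of $J_M$.

**The random construction.** For $(a,i)\in[k]\times[n]$, independently choose
$$t_{a,i}=y_{a,i}+N_0\lfloor M\theta_{a,i}/N_0\rfloor\in\mathbb Z_M,$$
where $y_{a,i}$ is uniform on $Y$, and $\theta_{a,i}\in[0,1)$ is independent of it and has density $f$. Each value of $t_{a,i}$ has probability at most $\nu/M$.

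A *point* is a triple $u=(a,i,x)$ with $x\in B_a$. Its *cluster* is $(a,i)$ and its *position* is $\bar u=t_{a,i}+x\in\mathbb Z_M$.

An ordered pair of points $u=(a,i,x)$, $w=(b,j,x')$ has *value* $z=\bar u\circ\bar w$. It is a *candidate* if all of the following hold:

- $(a,b)\in E$ and $(x,x')\in\Pi_{ab}$;
- $z$ lies in an admissible block;
- $y_{a,i}=y(z)$ and $y_{b,j}=y'(z)$.

We bound three kinds of defect.

**Deficient values.** Fix $z$ in an admissible block and $(a,b)\in E$. Let $X$ count the candidates of type $(a,b)$ and value $z$.

Given $i,j$ and $(x,x')\in\Pi_{ab}$, such a candidate requires prescribed values of $y_{a,i}$ and $y_{b,j}$, which has probability $|Y|^{-2}$. It also requires $\lfloor M\theta_{a,i}/N_0\rfloor\circ\lfloor M\theta_{b,j}/N_0\rfloor$ to equal a prescribed residue $z/N_0+O(1)$ modulo $M/N_0$. By uniform continuity of $f$, this has probability
$$\big((f\circ f)(z/M)+o(1)\big)N_0/M,$$
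uniformly in $z$. Therefore, for large $M$,
$$\mathbb EX\ge n^2(1-\xi)\beta^2\,\frac{\gamma-o(1)}{(1+\xi)M}\ge(1+\xi)h .$$

By injectivity on $\Pi_{ab}$, we have $X=\sum_{i,j}X_{ij}$ with each $X_{ij}\in\{0,1\}$. The variables $X_{ij}$ and $X_{i'j'}$ are independent when $i\ne i'$ and $j\ne j'$. There are $O(n^3)=O(M^{3/2})$ pairs sharing exactly one cluster. Conditioning on that cluster shows that each such product has expectation at most $(\beta^2\nu/M)^2$. Thus $\operatorname{Var}X\le\mathbb EX+o(1)\le2\,\mathbb EX$. Since $\mathbb EX-h\ge\xi\,\mathbb EX/2$, Chebyshev's inequality gives
$$\Pr(X<h)\le\frac8{\xi^2h}\le8\xi .$$
Call $z$ *deficient* if $X<h$ for some type. The expected number of deficient values is at most $8k^2\xi M$.

**Spoiled candidates.** Call a candidate $(u,w)$ *spoiled* if there are distinct candidates $e,e'$ with values in the same block, such that $u$ is an endpoint of $e$ and $w$ is an endpoint of $e'$. Let $u'$ and $w'$ be the other endpoints of $e$ and $e'$. We claim that
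$$(\bar u\circ\bar u')-(\bar w'\circ\bar w)\in(-H,H)\pmod M.\tag{3}$$

For $\sigma=1$ this is immediate. For $\sigma=-1$, give each point of cluster $(a,i)$ the colour $\kappa(y_{a,i})$. By (1), the first entries of $e$ and $e'$ have the same colour, and so do their second entries. Also by (1), $u$ and $w$ have different colours, because $(u,w)$ is a candidate. Hence either $e=(u,u')$ and $e'=(w',w)$, or $e=(u',u)$ and $e'=(w,w')$. Both cases give (3).

Suppose that $u,w'$ share a cluster and that $w,u'$ share a cluster. Then $e$ and $e'$ join the same two clusters in the same order. This follows from (O) if $\sigma=1$, and from the previous paragraph if $\sigma=-1$. Their values then differ by a multiple of $H$ and lie in one block, so they are equal. Injectivity on $\Pi_{ab}$ gives $e=e'$, a contradiction.

The two endpoints of a candidate lie in different clusters. Therefore the cluster of $u$ or the cluster of $w$ occurs exactly once among the clusters of $u,u',w,w'$.

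Fix the points $u,w$ and only the *clusters* of $u',w'$, subject to this condition. There are at most $(kn\beta)^2(kn)^2$ choices. Write $t_u$ for the random shift of the cluster of $u$, and $x_u$ for the third entry of $u$. If the clusters of $w'$ and $u'$ have first entries $c$ and $c'$, then (3) implies
$$t_u+\sigma t_{u'}-t_{w'}-\sigma t_w\ \in\ -x_u+\sigma x_w+(B_c-\sigma B_{c'})+(-H,H).$$
The right side is a fixed set of size at most $2H\delta\beta^2$. One of the independent shifts occurs exactly once on the left, so the event has probability at most $2H\delta\beta^2\nu/M$. By (2), the expected number of spoiled candidates is at most
$$2H\nu k^4(n\beta)^4\delta/M\le\xi M .$$

**Crowded candidates.** Call a point *crowded* if the position of some other point is at cyclic distance less than $H$ from its own. Points in one cluster do not crowd each other. So the expected number of crowded points is at most $(kn\beta)^2\cdot2H\nu/M=O(1)$. Each point lies in $O(\sqrt M)$ candidates. The expected number of candidates with a crowded endpoint is therefore $o(M)$.

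**Conclusion.** Let $\mathcal R$ consist of the admissible blocks that contain no deficient value, no value of a spoiled candidate, and no value of a candidate with a crowded endpoint. Then
$$\mathbb E\,\Big|J_M\setminus\bigcup\mathcal R\Big|\le(8k^2+2)H\xi M+o(M)<\eta M .$$
Fix an outcome for which this size is at most $\eta M$ and all $\theta_{a,i}$ lie in $\operatorname{supp}f$.

Take as edges the candidates with values in $\bigcup\mathcal R$, and as vertices their endpoints. No vertex is crowded, so we may identify vertices with their positions. A point $u$ in cluster $(a,i)$ satisfies $\bar u/M=\theta_{a,i}+O(1/M)$. Properties (i)–(iii) follow. ∎

## 5. Two algebraic lemmas

Take a structure as in Proposition 7, and number the blocks of $\mathcal R$ as $1,\dots,R$. An edge *belongs to* the block containing its value. Let $V_r$ be the set of endpoints of edges belonging to block $r$.

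By (O), the reverse of an edge is never an edge. Together with (iii), this gives two facts.

- **(M1)** Each vertex of $V_r$ lies on exactly one edge belonging to block $r$.
- **(M2)** An edge with both endpoints in $V_r$ belongs to block $r$.

**Lemma 8.** *Let $p>k$ be prime and $D=2R+1$. Give each edge $e$ an arbitrary label $c(e)\in\mathbb F_p$. There are sets $X_u\subseteq\mathbb F_p^D$ of size $p^R$, one for each vertex, such that for every edge $e=(u,w)$ belonging to block $r$,*
$$X_u\circ X_w\supseteq\{\zeta\in\mathbb F_p^D:\zeta_r=c(e)\}.$$

*Proof.* For $u\in U_a$ and $j\in[R]$, define
$$\ell_{u,j}(s)=\begin{cases}as&\text{if }u\notin V_j,\\ c(e')&\text{if $u$ is the first entry of an edge $e'$ of block $j$},\\ 0&\text{if $u$ is the second entry of an edge of block $j$}.\end{cases}$$
This is well defined by (M1). Let $F_u$ be the set of $j$ for which the middle case applies. Put
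$$X_u=\Big\{\Big(\ell_{u,1}(s_1),\dots,\ell_{u,R}(s_R),\ s_1,\dots,s_R,\ \sum_{j\in F_u}s_j\Big):s\in\mathbb F_p^R\Big\}.$$

Let $e=(u,w)$ belong to block $r$, and let $\zeta_r=c(e)$. We find parameters $s$ for $X_u$ and $s'$ for $X_w$ that represent $\zeta$.

For $j\ne r$, (M2) shows that at most one of $u,w$ lies in $V_j$. The affine functions $\ell_{u,j}$ and $\ell_{w,j}$ therefore have different slopes, and we can solve
$$\ell_{u,j}(s_j)+\sigma\ell_{w,j}(s'_j)=\zeta_j,\qquad s_j+\sigma s'_j=\zeta_{R+j}.$$
Coordinate $r$ is correct for all $s_r,s'_r$. Since $r\in F_u\setminus F_w$, we can choose $s_r$ to make the last coordinate correct. We then choose $s'_r$ to make coordinate $R+r$ correct. ∎

The next lemma supplies digit sets that absorb carries.

**Lemma 9.** *There are positive integers $d,C$, depending only on $k$, with the following property. For every integer $L\ge2$, with $N=L^{2d}$, there are sets of integers $P_a=-P_a\subseteq[-CN,CN]$ for $a\in[k]$ such that:*

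- *$|P_a|\le(L+C)^d$ and $|P_a-P_a|\le(2L+2C)^d$;*
- *for $a\ne b$, there is a complete residue system $T_{ab}$ modulo $N$ with $T_{ab}+[-4,4]\subseteq P_a+P_b=P_a\circ P_b$.*

*Proof.* Let $\ell>k$ be prime, let $\omega$ be a primitive $\ell$-th root of unity, and identify $\mathbb Z[\omega]$ with $\mathbb Z^d$, where $d=\ell-1$. Put $\omega_a=(\omega^a-1)/(\omega-1)$. For $a\ne b$, the difference
$$\omega_a-\omega_b=\omega^b\,\frac{\omega^{a-b}-1}{\omega-1}$$
is a cyclotomic unit. Define $G_a:\mathbb Z^d\to\mathbb Z^{2d}$ by $G_ax=(x,\omega_ax)$. Then $G_{ab}(x,x')=G_ax+G_bx'$ is an automorphism of $\mathbb Z^{2d}$.

Let $\phi(z)=\sum_{i=1}^{2d}z_iL^{i-1}$. Let $S$ be the matrix with $Se_i=e_{i+1}$ for $i<2d$ and $Se_{2d}=0$. Then $\phi$ maps $(LI-S)\mathbb Z^{2d}$ into $N\mathbb Z$.

Fix $a\ne b$ and write $G=G_{ab}$. Given an integer $t$, reduce $te_1$ modulo the lattice $(LI-S)G\mathbb Z^{2d}$. This gives an integer vector $w=(LI-S)G\theta$ with $\|\theta\|_\infty\le1/2$ and $\phi(w)\equiv t\pmod N$. For $|j|\le4$, the integer vector
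$$G^{-1}(w+je_1)=L\theta-G^{-1}SG\theta+jG^{-1}e_1$$
has sup norm at most $L/2+c$, where $c$ depends only on $k$. Define
$$P_a=\{\phi(G_ax):x\in\mathbb Z^d,\ \|x\|_\infty\le L/2+c\}.$$
Then $\phi(w)+j\in P_a+P_b$, so the numbers $\phi(w)$ for $0\le t<N$ form the required system $T_{ab}$. The remaining bounds follow from the definition of $P_a$ and the estimate $|\phi(z)|\le2L^{2d-1}\|z\|_\infty$. ∎

## 6. Proof of Theorem 4

Steps 1–3 do not depend on $v$ or $m$.

**Step 1: parameters and labels.** Choose $0<\eta<1/2$ with $4\eta\le\varepsilon$ and $(1+\eta)^3\le1+\varepsilon$. With $d,C$ from Lemma 9, put
$$C'=4C+3,\qquad H=\lceil2C'/\eta\rceil .$$
Choose a prime $p>\max(k,\,2C'|E|/\eta)$ so large that Proposition 7 applies with $h=\rho\lceil p/|E|\rceil$. Then $h/p\le(1+\eta)\rho/|E|$. Fix a structure from that proposition, with $M$ large in terms of $\eta$. Regard its vertices and blocks as lying in $[0,M)$.

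Partition $[0,p)$ into intervals $I_{ab}$, for $(a,b)\in E$, each of size at most $\lceil p/|E|\rceil$. By (ii), we can label the edges so that, for every $z\in\bigcup\mathcal R$, every $(a,b)\in E$ and every $c\in I_{ab}$, at least $\rho$ edges have value $z$, type $(a,b)$ and label $c$.

Take the sets $X_u$ from Lemma 8, with coordinates represented in $[0,p)$.

**Step 2: encoding in the integers.** Apply Lemma 9 with $L$ so large that $(1+C/L)^{d(D+1)}\le1+\eta$. Put $W_i=N(pN)^{i-1}$ for $1\le i\le D+1$, and $W=W_{D+1}$. For $u\in U_a$, define
$$\widetilde X_u=\Big\{y_0+\sum_{i=1}^DW_i(x_i+py_i):\ x\in X_u,\ y_0,\dots,y_D\in P_a\Big\}.$$
Since $W=N^{D+1}p^{2R+1}$, we have
$$|\widetilde X_u|\le(1+\eta)\sqrt{W/p},\qquad\widetilde X_u\subseteq[-(2C+2)W,\ (2C+2)W].\tag{4}$$

Call $n\in[0,MW)$ *good* if there are a block $r$ of $\mathcal R$ and a type $(a,b)\in E$ such that
$$\lfloor n/W\rfloor+[-C',C']\subseteq\text{block }r,\qquad\big(\lfloor n/W_r\rfloor\bmod p\big)+[-C',C']\subseteq I_{ab}.$$
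For fixed $\lfloor n/W\rfloor$, the residue $\lfloor n/W_r\rfloor\bmod p$ is equidistributed, because $pW_r\mid W$. Hence the number of $n$ that are not good and satisfy $\lfloor n/W\rfloor\in J_M$ is at most
$$\Big(\eta+\frac{2C'}H+\frac{2C'|E|}p\Big)MW\le3\eta MW.\tag{5}$$

**Step 3: good integers are covered.** We claim that for every good $n$ there are $\rho$ distinct edges $(u,w)$, each of which satisfies
$$n+jMW+[-4,4]\subseteq(Wu+\widetilde X_u)\circ(Ww+\widetilde X_w)\tag{6}$$
for some $j\in\{-1,0,1\}$.

Let $r$ and $(a,b)$ witness that $n$ is good. Extracting digits from the lowest place upward, write
$$n=t_0+\sum_{i=1}^DW_i(\zeta_i+pt_i)+Wz,\qquad t_i\in T_{ab},\quad\zeta_i\in[0,p),\quad z\in\mathbb Z .$$
Since $|t_i|\le2CN$, for each $i\le D+1$ we have
$$\Big|t_0+\sum_{l<i}W_l(\zeta_l+pt_l)\Big|\le(2C+1)(W_1+\dots+W_i)\le(4C+2)W_i .$$
Thus $z$ is within $C'$ of $\lfloor n/W\rfloor$, and $\zeta_r$ is congruent modulo $p$ to an integer within $C'$ of $\lfloor n/W_r\rfloor$. So $z$ lies in block $r$ and $\zeta_r\in I_{ab}$.

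There are at least $\rho$ edges with value $z$, type $(a,b)$ and label $\zeta_r$. Let $(u,w)$ be one of them. As integers, $u\circ w=z+jM$ with $|j|\le1$. By Lemma 8, there are $x\in X_u$ and $x'\in X_w$ such that, as integers,
$$x_i\circ x'_i=\zeta_i+p\,b_i,\qquad|b_i|\le1\qquad(1\le i\le D).$$
Given an integer $e$ with $|e|\le4$, Lemma 9 provides $y_i\in P_a$ and $y'_i\in P_b$ with
$$y_0\circ y'_0=t_0+e,\qquad y_i\circ y'_i=t_i-b_i\quad(1\le i\le D).$$
The corresponding elements of $Wu+\widetilde X_u$ and $Ww+\widetilde X_w$ represent $n+jMW+e$. This proves (6).

**Step 4: an arbitrary modulus.** Let $v$ be large, and let $Q$ be the largest $2d$-th power with $MWQ\le v$. As $MW$ is fixed and $Q\to\infty$, we have
$$0\le v-MWQ=O(Q^{1-1/(2d)})<Q .$$

Apply Lemma 9 again, with $Q$ in place of $N$, and reduce the resulting sets modulo $Q$. Each has a difference set of size $O(\sqrt Q)$, and $m=O(Q^{1/4})$. We can therefore greedily choose $m$ pairwise disjoint translates of the $a$-th set in $\mathbb Z_Q$. Let $P^*_a\subseteq[0,Q)$ represent their union. Then $|P^*_a|\le(1+\eta)m\sqrt Q$. For $a\ne b$, every residue modulo $Q$ equals $s\circ s'$ for at least $m^2$ pairs $(s,s')\in P_a^*\times P_b^*$, one from each pair of translates.

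For $u\in U_a$, put
$$A(u)=Q(Wu+\widetilde X_u)+P^*_a,$$
and let $A_a$ be the reduction modulo $v$ of $\bigcup_{u\in U_a}A(u)$.

By (4), $A(u)$ lies within $(2C+3)WQ$ of $QWu$. By (i), these centres have cyclic distance at least $HWQ$ in $\mathbb Z_v$, and $H>4C+6$. So each $A(u)$ embeds in $\mathbb Z_v$, and the images are pairwise disjoint. Since $M$ is large, (i) also gives (b).

For (a), we have
$$|A_a|^2\le(1+\eta)^5\,\frac{hM}\gamma\cdot\frac Wp\cdot m^2Q\le(1+\eta)^6\,\frac{m^2\rho v}{\gamma|E|}.$$

For (c), let $0\le z<MWQ$ and suppose that $n=\lfloor z/Q\rfloor$ is good. Take one of the $\rho$ edges $(u,w)$ from Step 3, with its type $(a,b)$ and its integer $j$. For each of $m^2$ pairs $(s,s')\in P^*_a\times P^*_b$ with $s\circ s'\equiv z+jv\pmod Q$, write
$$z+jv=Q(n+jMW+e)+s\circ s'.$$
Here $eQ=(z-nQ)+j(v-MWQ)-(s\circ s')$, so $|e|\le4$. By (6), the pair $(s,s')$ extends to a representation of $z+jv$ in $A(u)\circ A(w)$. Different edges, and different pairs $(s,s')$, give different representations modulo $v$. So $z$ has at least $\rho m^2$ representations.

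Let $Z$ consist of those $z\in J_v$, taken in $[0,v)$, for which $z\ge MWQ$ or $\lfloor z/Q\rfloor$ is not good. It is a union of $O(MW)$ intervals, a bound independent of $v$. For $z<MWQ$, the number $\lfloor z/(QW)\rfloor/M$ is within $2/M$ of $z/v$. So $\lfloor z/(QW)\rfloor\in J_M$ for all but $O(v/M)$ elements $z\in J_v$, with an absolute implied constant. By (5),
$$|Z|\le3\eta v+O(v/M)\le\varepsilon v.\qquad∎$$

## 7. Applications

### 7.1 Proof of Theorem 1

We may assume $\varepsilon\le1$.

**Large index: $\rho\ge\log^2v$.** Here a random construction suffices, as in [26]. Use each residue independently with probability $(1+\varepsilon/2)\Lambda/v$, and place it in a uniformly random one of the $q$ sets.

For $z\ne0$, the expected number of $x$ such that $x$ and $x+z$ lie in different sets is $(1+\varepsilon/2)^2\rho$. This lies between $(1+\varepsilon)\rho$ and $3\rho$. Partition $\mathbb Z_v$ into three classes, none containing a pair $x,x+z$. Within each class, the events being counted are independent. By Chernoff's bound, the count in one class falls more than $\varepsilon\rho/3$ below its mean with probability at most $\exp(-\varepsilon^2\rho/54)$.

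A union bound shows that we obtain a DSS of index $\rho$ with probability $1-o(1)$. By Markov's inequality, the redundancy is at most $(1+\varepsilon)\Lambda$ with probability at least $\varepsilon/4$. So both events can occur together.

**Small index: $\rho<\log^2v$.** Choose $q_0$ and $\rho_0$ large, and $\eta$ small, in terms of $\varepsilon$. Apply Theorem 4 with error $\eta$ and
$$\sigma=-1,\quad f\equiv1,\quad\gamma=1,\quad J=[\eta,\tfrac12-\eta],\quad k=\min(q,q_0),$$
where $E$ contains all $k(k-1)$ ordered pairs. If $\rho\le\rho_0$, use multiplicity $\rho$ and $m=1$. Otherwise use multiplicity $1$ and $m=\lceil\sqrt\rho\,\rceil$. Only finitely many instances of the theorem are involved, so all estimates are uniform in $q$ and $\rho$.

We obtain disjoint sets whose union $A$ satisfies
$$|A|\le(1+\varepsilon/2)\Lambda\le3\sqrt{\rho v}.$$
Every $z\in[1,v/2]$ has $\rho$ representations between different sets, except for $z$ in a union $Z$ of $O(1)$ intervals with $|Z|\le4\eta v$. By symmetry, it remains only to cover $Z$.

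First let $Z'=Z\cap[v^{2/3},v/2]$. Put $s=\lceil\sqrt{\eta v/\rho}\,\rceil$ and $F=[0,2\rho s)$, and let $G$ be the set of multiples of $s$ in $Z'+F$. For large $v$, the sets $F$ and $G$ are disjoint in $\mathbb Z_v$, and
$$|F|+|G|\le2\rho s+|Z|/s+O(\rho)\le7\sqrt{\eta\rho v}.$$
Each $z\in Z'$ has $2\rho$ representations in $G-F$. By averaging, some translate of $F\cup G$ meets $A$ in at most $21\sqrt\eta\,\rho\le\rho$ elements. Delete these elements from the translate. Each deletion destroys at most one representation of a given $z$. Add the rest of the translated $F$ to $A_1$, and the rest of the translated $G$ to $A_2$.

For the small differences, let $\ell=\lceil v^{1/3}\rceil$, $F'=[0,\ell)$ and $G'=\{\ell,2\ell,\dots,\ell^2\}$. Then $G'-F'=[1,\ell^2]$. Add $\rho$ translates of the pair $(F',G')$ to $(A_1,A_2)$, each disjoint from everything used before. This is possible because at each stage only $O(\ell\sqrt{\rho v})=o(v)$ translations are forbidden.

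The result is a DSS of index $\rho$. We have added at most $(7\sqrt\eta+o(1))\sqrt{\rho v}\le\varepsilon\Lambda/2$ elements.

Finally, if $(1+\varepsilon)\Lambda>v$ and a DSS exists, its redundancy is at most $v<(1+\varepsilon)\Lambda$. Together with Levenshtein's lower bound, this gives the uniform asymptotic formula. ∎

### 7.2 Proof of Theorem 2

We use the following completion step.

**Completion.** Suppose $Z\subseteq[0,n]$ is a union of $O(1)$ intervals and $|Z|\le\eta n$, where $\eta<1$. Put $s=\lceil\sqrt{\eta n}\,\rceil$. Let $A'$ consist of $[0,s]$, the number $n$, and the multiples of $s$ in $[0,n]$ within distance $s$ of $Z$. Then
$$A'\subseteq[0,n],\qquad|A'|\le2\sqrt{\eta n}+O(1),\qquad Z\subseteq(A'+A')\cap(A'-A').$$

Both lower bounds in Theorem 2 follow by counting pairs. The upper bound in part 1 follows from Theorem 1 with $\rho=1$ and $q$ large.

For part 2, apply Theorem 4 with $\sigma=1$, $f\equiv1$, $\gamma=1$, $J=\mathbb T$, $E=\{(a,b):a<b\}$ and $\rho=m=1$. After completion, we have a sum basis of size at most
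$$(1+\varepsilon)\sqrt{2kv/(k-1)}+2\sqrt{\varepsilon v}+O(1).$$
Take $k$ large and $\varepsilon$ small. ∎

### 7.3 Proof of Theorem 3

**Lower bounds.** These arguments are standard; compare [15, 6].

Suppose $A$ represents each of $1,\dots,n$ as a difference at least $\rho$ times. The density
$$\sqrt{n/\rho}\,\sum_{x\in A}\mathbf 1_{[x/n,(x+1)/n)}$$
has mass $|A|/\sqrt{\rho n}$. Its autocorrelation is at least $1$ at $0,1/n,\dots,1$ and is linear between these points. Hence $\Delta_\rho(n)^2\ge c_1\rho n$.

For the other two problems, take bases $A_n$ along a sequence realizing the lower limit. They have size $O(\sqrt n)$. The measures $\mu_n=n^{-1/2}\sum_{x\in A_n}\delta_{x/n}$ on $[0,1]$ have a weakly convergent subsequence. Its limit $\mu$ has mass $\lim|A_n|/\sqrt n$, and $\mu_n\circ\mu_n\to\mu\circ\mu$ weakly.

For rulers, every integer in $[0,n]$ has a representation, so $\mu*\tilde\mu\ge\lambda$. For sums, all but at most $|A_n|$ of these integers have at least two ordered representations, so $\mu*\mu\ge2\lambda$.

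**Upper bounds.** For differences, put $\chi=1$ and let $E$ contain all ordered pairs of distinct elements of $[k]$. For sums, put $\chi=2$ and $E=\{(a,b):a<b\}$. In both cases $\chi|E|=k(k-1)$. For $c_2$ and $c_3$, take $\rho=1$.

Let $\mu$ be feasible for the relevant constant, and let $\delta>0$ be small. Push $\mu$ forward under $x\mapsto2\delta+(1-4\delta)x$. Then convolve it with a continuous probability density supported in $[-\delta,\delta]$. This gives a bounded continuous function $g\ge0$ of mass $\|\mu\|$, with $g\circ g\ge\chi$ on $[6\delta,1-6\delta]$.

For $c_2$ and $c_3$, the function $g$ is supported in $[\delta,1-\delta]$. For $c_1$, multiply $g$ by a continuous cutoff with compact support. This changes $g\circ g$ pointwise by at most $2\|g\|_\infty$ times the discarded mass. In all cases we may thus assume that $g$ has compact support and
$$\|g\|_1\le\|\mu\|,\qquad g\circ g\ge(1-\delta)\chi\quad\text{on }[6\delta,1-6\delta].$$

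Choose an integer $T\ge10$ with $\operatorname{supp}g\subseteq[-T/10,T/10]$. Apply Theorem 4 with $v=Tn$, $m=1$, $\varepsilon=\delta/T$ and
$$f(x)=\frac{Tg(Tx)}{\|g\|_1}\quad(|x|\le\tfrac12),\qquad J=\Big[\frac{6\delta}T,\frac{1-6\delta}T\Big],\qquad\gamma=\frac{(1-\delta)\chi T}{\|g\|_1^2}.$$
Lift $\bigcup A_a$ to a set $A\subseteq(-v/2,v/2]$. By (b), $A\subseteq[-v/5,v/5]$. So every representation modulo $v$ of an integer in $[0,n]$ is a representation in $\mathbb Z$. For $c_2$ and $c_3$, (b) also gives $A\subseteq[0,n]$. By (a),
$$|A|^2\le\frac{(1+\delta)^2}{1-\delta}\cdot\frac k{k-1}\,\|\mu\|^2\rho n .$$

The integers in $[0,n]$ with fewer than $\rho$ representations lie in $O(1)$ intervals of total size at most $14\delta n$. Add the completion set $A'$ of Section 7.2. For $\Delta_\rho$, add $\rho$ disjoint translates of $A'$ instead. This costs at most $2\rho\sqrt{14\delta n}+O(1)$ elements. Let $n\to\infty$, then $\delta\to0$ and $k\to\infty$, and take the infimum over $\mu$. This proves the three limits.

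**Numerical bounds.** Clearly $c_1\le c_2$, and the measure of Chen and Gu gives $c_2<2.436778$.

For a bound that can be checked by hand, take $\mu=\frac5{18}\delta_0+x\,dx$ on $[0,1]$. Its mass is $7/9$. On $(0,1)$, the measure $\mu*\tilde\mu$ has density
$$\frac{5t}{18}+\int_0^{1-t}x(x+t)\,dx=\frac13-\frac{2t}9+\frac{t^3}6\ \ge\ \frac{19}{81},$$
with equality at $t=2/3$. Rescaling gives $c_2\le49/19$.

For sums, take the density $\sqrt{2/(\pi x)}$ on $(0,1]$. Since $\int_0^t(x(t-x))^{-1/2}\,dx=\pi$, its self-convolution equals $2$ on $(0,1]$. Its squared mass is $8/\pi$. ∎

## 8. Remarks

For fixed $q,\rho,\varepsilon$, the systems in Theorem 1 can be constructed deterministically in time polynomial in $v$. Steps 1–3 of Section 6 produce one finite object independent of $v$, and each later choice is explicit or is a search over at most $v$ translations.

The threshold $v_0$ given by the proof is enormous, so the results do not yield better codes or rulers of practical length. Finding good error terms remains open. So does finding the exact values of $c_1,c_2,c_3$, which is now a purely analytic problem. In particular, I do not know whether $c_1=c_2$ or whether $c_3=8/\pi$. The questions about $c_2$ and $c_3$ correspond to Erdős Problems 170 and 791 [5].
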